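\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\St}{\mathscr{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\boldpoint}[1]{\medskip\par\noindent\textbf{#1}}
\newcommand{\step}[1]{\smallskip\par\noindent\emph{#1}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[The Schwarzian and Borel summation]{The Schwarzian Derivative, Shear-Bend Coordinates, and Borel Summation on Compact Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schwarzian equation with a large parameter has a formal solution,
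whose periods are power series in the inverse of the parameter. We
prove that on a compact Riemann surface these series are resurgent,
for every nonzero holomorphic quadratic differential. They can be Borel
summed in every direction that contains no saddle connection, although
all trajectories in such a direction are dense.

When the zeros of the differential are simple, the Borel sum is exactly
the shear-bend cocycle of the holonomy. This gives a formula for the
hyperbolic geometry of a $\CP^1$ structure in terms of its Schwarzian.

As applications we obtain a wall-crossing formula on closed surfaces,
and we compute the grafting lamination along a generic ray of $\CP^1$
structures up to an exponentially small error.
\end{abstract}

\maketitle

\section{Introduction}

A $\CP^1$ structure on a compact Riemann surface $X$ of genus at least
two can be described analytically, by its Schwarzian derivative in the
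space $Q(X)$ of holomorphic quadratic differentials, or geometrically,
by a pleated plane in hyperbolic space. Dumas \cite{D1} showed that the
two descriptions agree to first order. If $\phi_T(\lambda)$ is the
Schwarzian of the structure with grafting lamination $\lambda$, and
$\phi_F(\lambda)$ is the Hubbard--Masur differential of $\lambda$
\cite{HM}, then
\begin{equation}\label{eq:dumas}
\|2\phi_T(\lambda)+\phi_F(\lambda)\|_1\le
C(X)\bigl(1+\|\phi_F(\lambda)\|_1^{1/2}\bigr).
\end{equation}
The purpose of this paper is to find the identity that lies behind this
estimate.

Fix $q,\phi_0\in Q(X)$ with $q\ne0$. For $t\in\C$, let $Z_t$ be the
structure with Schwarzian $\phi_0-\frac12t^2q$, with developing map
$f_t$ and holonomy $\rho_t$. Remove the zeros of $q$ from $X$, and let
$\Sigma$ be the double cover on which $\sqrt q=dz$ is defined. In the
flat coordinate $z$ the Schwarzian of $f_t$ is $v-\frac12t^2$, where
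the function $v$ is the Schwarzian of $f_0$. The substitution
$f_t=\exp\int P\,dz$ leads to the equation
\begin{equation}\label{eq:formal}
\frac{P''}{P}-\frac32\Bigl(\frac{P'}{P}\Bigr)^2-\frac12P^2=v-\frac12t^2 .
\end{equation}
It has a unique formal solution $P=t+\sum_{n\ge1}P_nt^{1-2n}$. Here
$P_1=-v$, and each $P_n$ is a polynomial in $v$ and its derivatives.
The cohomology classes $\zeta=[dz]$ and $\Pi_n=[P_n\,dz]$ in
$H^1(\Sigma;\C)$ are the coefficients of the \emph{Voros series}
$t\zeta+\sum\Pi_nt^{1-2n}$. We normalize its Borel transform as
\[
B(\xi)=\sum_{n\ge1}\Pi_n\frac{\xi^{2n}}{(2n)!}.
\]
This is a second primitive of the usual Borel transform. The two
integrations allow estimates that are uniform in the direction.

Call $\theta\in\R$ \emph{regular} if $q$ has no saddle connection in
the direction $\arg dz=\theta$. All but countably many directions are
regular.

\begin{thm}\label{thm:resurgence}
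For all $X$, $\phi_0$ and $q\neq0$, the series $B$ converges near the
origin and has the following properties.
\begin{enumerate}
\item[(i)] For each $L>0$ there is a finite set $\Omega_L\subset\C$,
consisting of sums of periods of saddle connections, such that $B$
continues analytically along every path of length less than $L$ that
starts at $0$ and afterwards avoids $\Omega_L$.
\item[(ii)] For each regular $\theta$, the function $B$ continues along
the whole ray $e^{i\theta}\R_+$ and satisfies
$|B(\xi)|\le Ce^{T|\xi|}$ there. The constants $C$ and $T$ do not
depend on $\theta$.
\end{enumerate}
\end{thm}

Property (i) says that the Voros series is \emph{resurgent}. Property
(ii) allows us to form its Borel sum
\begin{equation}\label{eq:sum}
\Pi_\theta(t)=t\zeta+t^2\int_0^{e^{i\theta}\infty}B(\xi)\,e^{-t\xi}\,d\xi,
\qquad \Re(te^{i\theta})>T.
\end{equation}

Suppose now that the zeros of $q$ are simple. The foliation in a
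regular direction $\theta$ then straightens to a maximal geodesic
lamination $\lambda_\theta$. The transverse cocycles of
$\lambda_\theta$ are the odd cohomology classes of $\Sigma$.

\begin{thm}\label{thm:shearbend}
If $q$ has simple zeros, there is a constant $T$ with the following
property. For every regular $\theta$ and every $t$ with
$\Re(te^{i\theta})>T$, the representation $\rho_t$ is the holonomy of a
pleated plane with pleating locus $\lambda_\theta$, and its shear-bend
cocycle is $\Pi_\theta(t)$ modulo $2\pi i$.
\end{thm}

The cocycle determines the representation by an explicit convergent
product (\S\ref{sec:stokes}). Thus \eqref{eq:sum} computes $\rho_t$
exactly from the periods of the meromorphic differentials $P_n\,dz$.

\boldpoint{The exact WKB method.} For differentials with poles,
statements of this kind belong to the theory begun by Voros \cite{V}
and \'Ecalle \cite{E}, and developed in \cite{DDP,IN}. Gaiotto, Moore
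and Neitzke related WKB asymptotics to shear coordinates for ideal
triangulations \cite{GMN1}, and Allegretti identified the Borel sums
with these coordinates \cite{A}. Nikolaev proved summability and
resurgence of formal solutions in the presence of poles \cite{N1,N2}.
Numerical experiments for polynomial differentials appear in \cite{DN}.

That theory uses the poles in an essential way: a generic trajectory
runs into a pole, where solutions can be normalized, and the critical
trajectories cut the surface into finitely many pieces. When $q$ is
holomorphic, the trajectories in a regular direction are dense in $X$,
and the directions of saddle connections are dense in the circle. The
results we know for this case are asymptotic. Besides \eqref{eq:dumas},
they include the description of holonomy limits in \cite{D2} and the
estimates for pleated surfaces in \cite{Ba}. Kontsevich and Soibelman
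\cite{KS} conjecture that resurgence holds in general for series that
arise from analytic wall-crossing structures, with WKB series on curves
among their motivations. Theorem \ref{thm:resurgence} proves resurgence
for second-order equations on compact curves, with no restriction on
the zeros of $q$. We do not treat equations of higher order.

\boldpoint{Abelianization.} For each regular direction we describe
$\rho_t$ by a flat line bundle on $\Sigma$ and finitely many Stokes
multipliers. The formula that recovers the representation from these
data is the nonabelianization of \cite{GMN2}; for hyperbolic surfaces
it goes back to Thurston \cite{T2} and Bonahon \cite{Bo}. The inverse
construction uses infinite products of parabolic transformations, as in
the work of Bonahon--Dreyer \cite{BD} and Fenyes \cite{F}. What we need
from it is an estimate that is uniform in the direction.

\boldpoint{Analytic methods.} We never estimate the coefficients
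$\Pi_n$, or solve a convolution equation in the Borel plane. Instead we
regard a change of direction as a holomorphic map between regions in a
complex torus, a point of view taken from \cite{KS}. This map stays
close to the identity on a large region, which forces its Fourier
series to be supported in a thin cone. The series then gives a rule for
moving the branch cut of a Laplace integral. Repeated use of the rule
continues $B$ along any path.

\boldpoint{Applications.} Theorem \ref{thm:wall} extends the formula of
Delabaere--Dillinger--Pham to closed surfaces, and shows that saddle
connections do produce singularities of $B$. Theorem \ref{thm:thurston}
returns to \eqref{eq:dumas}: if $q$ has simple zeros, the grafting
lamination of $Z_t$ is $\Im\Pi_\theta(t)+O(e^{-ct})$, and
$2\phi_T+\phi_F$ has a complete asymptotic expansion along the ray.
Theorem \ref{thm:local} gives resurgence and summability of the formal
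solution $P$ itself.

\boldpoint{Outline of the paper.} Flat structures and Stokes data are
introduced in \S\S\ref{sec:flat}--\ref{sec:stokes}. The abelianization
is constructed in \S\ref{sec:abel} and applied to $\rho_t$ in
\S\ref{sec:osc}. The Fourier series is studied in \S\ref{sec:fourier}
and the Laplace integrals in \S\ref{sec:borel}. The main theorems are
proved in \S\ref{sec:proof}, and the applications in
\S\S\ref{sec:wall}--\ref{sec:local}.

\boldpoint{Notational conventions.} The letters $C,c$ denote positive
constants that may change from line to line. They may depend on
$(X,q)$, and are uniform for $\phi_0$ in a bounded set and for angles
in a bounded interval. Angles, including $\arg t$, are real numbers and
are not reduced modulo $2\pi$.

\section{Flat structures}\label{sec:flat}

The cover $\Sigma$ has an involution $\iota$ with $\iota^*dz=-dz$. It
has two components if $q$ is a square. Let $\overline\Sigma=\Sigma\cup V$
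be the closed surface obtained by filling the punctures, and let
$\widehat\Sigma$ be the compact surface obtained by replacing each
point of $V$ with its circle of directions. Let $\widetilde\Sigma$ be
the pullback of $\Sigma$ to the universal cover of $X$.

Let $H$ be the $(-1)$-eigenspace of $\iota$ in
$H^1(\overline\Sigma,V;\C)$, with real points $H_\R$ and integral
points $H_\Z$. We also regard $\zeta$ as an element of $H$. Fix a
triangulation of $X$ by saddle connections. Each $a\in H$ is
represented by a unique closed form with constant coefficients on each
triangle. We denote this form by $a$ and its supremum norm by $\|a\|$.
The lattice $\Gamma=\operatorname{Hom}(H_\Z,\Z)$ carries the dual norm.
Its elements are represented by sums of edges, so $\zeta(\gamma)$ is a
sum of periods of saddle connections for each $\gamma\in\Gamma$.

Put
\[
x_\vartheta=\Re(e^{-i\vartheta}\zeta),\qquad y_\theta=\Im(e^{-i\theta}\zeta).
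\]
If $|\theta-\vartheta|<\pi/2$ then $x_\vartheta\wedge y_\theta>0$. For
$(x,y)\in H_\R^2$ sufficiently close to such a pair, the form $x+iy$
defines a flat structure that is bi-Lipschitz to the original one and
has the same cone angles. We call $(x,y)$ a \emph{transverse pair}. Its
horizontal lines, or \emph{leaves}, are the curves on which $y$
vanishes, oriented so that $x$ is positive. Its \emph{vertical} lines
are those on which $x$ vanishes. All estimates below are uniform on
compact sets of transverse pairs.

A leaf that starts at a point of $V$ is a \emph{ray}, and its initial
point on $\partial\widehat\Sigma$ is its \emph{foot}. A zero of order
$k$ gives $k+2$ rays, one in each sector between consecutive vertical
lines in which $x$ is positive in the outward direction. The feet move
continuously with $y$, so we can use one set of labels $r$ for the rays
of all the foliations under consideration. The rays and their images
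under $\iota$ are the \emph{critical leaves}.

We call $y$ \emph{regular} if it has no saddle connections. In that
case, a point of a critical leaf will always be taken together with one
of its two sides. It then lies on a unique bi-infinite leaf, which
passes the zero on that side.

A leaf segment of unit length meets a bounded number of triangles.
Hence a path made of boundedly many straight segments of bounded length
crosses the first $\ell$ units of the critical leaves at most
\begin{equation}\label{eq:count}
C(1+\ell)
\end{equation}
times. This applies in particular to horizontal and vertical segments
of bounded length for any other transverse pair.

\begin{lem}\label{lem:loops}
If $\theta$ is regular, then $H_1(\Sigma;\C)$ is spanned by closed
polygonal curves whose direction is everywhere within $\pi/12$ of
$\theta$.
\end{lem}

\begin{proof}
The flow in direction $\theta$ is minimal on each component of
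$\Sigma$. The first return map to a short transversal cuts the
component into rectangles. The transversal, together with one leaf
segment from each rectangle, is a graph whose complementary regions are
disks with at most one puncture. So the first return loops span the
homology. If the transversal is short enough, the closing segment of
each loop can be absorbed by tilting the loop slightly in a fixed flat
box.
\end{proof}

\section{Stokes data}\label{sec:stokes}

A \emph{Stokes datum} $s=(\omega,\sigma)$ consists of a piecewise
smooth closed form $\omega$ on $\widehat\Sigma$ with
$\iota^*\omega=-\omega$, and a number $\sigma_r\in\C^*$ at the foot of
each ray. When the foot moves, or when we move away from it, $\sigma_r$
is continued by the rule $d\sigma_r=-\sigma_r\omega$. We identify
$(\omega,\sigma)$ with $(\omega-d\log h,\,h\sigma)$ for every
$h:\widehat\Sigma\to\C^*$ satisfying $h\circ\iota=1/h$. The Stokes data
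form a finite-dimensional abelian complex Lie group, on which we fix an
invariant metric. The space $H$ acts by
\[
e^a(\omega,\sigma)=(\omega+a,\sigma),
\]
and $2\pi iH_\Z$ acts trivially.

Given a regular $y$, the \emph{transport} along a path $\beta$ is the
ordered composition of the following M\"obius transformations:
\begin{enumerate}
\item[(a)] $w\mapsto e^{-\int\omega}w$ along the arcs of $\beta$;
\item[(b)] $w\mapsto w\pm\sigma_r$ at each crossing of a ray $r$, with
the plus sign for a crossing from right to left;
\item[(c)] at each crossing of $\iota r$, the conjugate by
$w\mapsto1/w$ of the factor that (b) assigns to $\iota\beta$.
\end{enumerate}
There may be infinitely many crossings. To define the product, move all
the factors (a) to one end. The remaining product converges absolutely
if $\sum|\sigma_r|$, taken over the crossings, is finite. By
\eqref{eq:count} this is so if $\sigma_r$ decays exponentially along
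the rays.

The transport around a rectangle is trivial, because the two vertical
sides cross the same critical leaves in the same order. Using
$w\mapsto1/w$ to change sheets, we obtain a representation of the
fundamental group of $X$ minus the zeros. Shrinking a loop around a
zero shows that its monodromy is the finite product along the boundary
circle, with one factor (b) or (c) for each foot. Let $\St$ be the
analytic set of data for which all these finite products are trivial.
It is invariant under $H$ and independent of $y$. For $s\in\St$ we
obtain a representation
\[
N_y(s):\pi_1X\to\PSL_2\C .
\]

A \emph{framing} of a representation $\rho$ is a locally bounded family
of M\"obius coordinates $w_p$ on $\CP^1$, for $p\in\widetilde\Sigma$,
such that $w_{\iota p}=1/w_p$ and $w_{gp}=w_p\circ\rho(g)^{-1}$ for
$g\in\pi_1X$. Thus $\rho=N_y(s)$ means that $\rho$ has a framing for
which $w_{p'}\circ w_p^{-1}$ is the transport from $p$ to $p'$.

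Our base point is the datum $s_0$ given by
\begin{equation}\label{eq:base}
\omega=0,\qquad
\sigma_r=-2i\cos\frac{\pi}{k+2}\quad\text{at a zero of order }k .
\end{equation}
It lies in $\St$, because $w\mapsto1/(w+\sigma_r)$ has order $k+2$. Fix
a small neighborhood $U$ of $s_0$ in $\St$, with uniformly bounded
representatives. We shrink it when necessary. For $s'\in U$, the
representation $N_y(e^as')$ is defined, and holomorphic in $(a,s')$, as
soon as $\Re a$ exceeds a fixed constant on the unit tangent vectors of
the leaves. We say that $s=e^as'$ has \emph{scale} $(\tau,x)$ if
$s'\in U$ and $\Re a=\tau x$.

\begin{lem}\label{lem:diag}
Let $(x,y)$ be a transverse pair with $y$ regular, and let $s$ have
scale $(\tau,x)$ with $\tau$ large. Let $\beta$ be a path from $p$ to
$p'$ as in \eqref{eq:count}, at a definite distance from $V$, along
which $x\ge0$. Then, for the framing of $N_y(s)$, the map
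$w_p\circ w_{p'}^{-1}$ is represented by a matrix of determinant
$e^{-\int_\beta\omega}$ that is within $Ce^{-c\tau}$ of
$\diag(1,e^{-\int_\beta\omega})$.
\end{lem}

\begin{proof}
At distance $\ell$ along a ray we have $|\sigma_r|\le Ce^{-c\tau\ell}$,
and $\ell$ is bounded below at the crossings with $\beta$. So the sum
of $|\sigma_r|$ over the crossings is at most $Ce^{-c\tau}$. Represent
the inverses of the factors (a) by the matrices
$\diag(1,e^{-\int\omega})$. Since $x\ge0$, the product of their norms
over any subdivision of $\beta$ is bounded. Expanding the product of
the unipotent factors gives the estimate.
\end{proof}

If $\beta$ is closed and $x(\beta)>0$, one eigenvalue of this matrix is
$1+O(e^{-c\tau})$. The determinant then gives the other one. So the
complex translation length of $\beta$ is
\begin{equation}\label{eq:length}
\mathscr L_\beta(N_y(s))=\int_\beta\omega+O(e^{-c\tau})\pmod{2\pi i}.
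\end{equation}

\section{Abelianization and pleated planes}\label{sec:abel}

We now invert $N_y$. Fix a transverse pair $(x,y)$, and let $\delta$ be
much smaller than its shortest saddle connection. A zero of order $k$
has a neighborhood in $X$ made of $k+2$ rectangles
$[-\delta,\delta]\times[0,\delta]$, glued along the halves of their
bottom sides. We call these glued segments \emph{slits}. Let
$\Sigma_\delta$ be the part of $\Sigma$ that lies outside the interiors
of these neighborhoods.

Let $s=(\omega,\sigma)$ have scale $(\tau,x)$, and let
$\epsilon\ge e^{-\tau\delta}$. We say that $\rho$ is
\emph{$\epsilon$-close} to $s$ if it has a framing over $\Sigma_\delta$
with two properties.
\begin{enumerate}
\item[(A1)] For each vertical or forward horizontal segment in
$\Sigma_\delta$ from $p$ to $p'$, of length at most $\delta$, the map
$w_p\circ w_{p'}^{-1}$ is represented by a matrix within $\epsilon$ of
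$\diag(1,e^{-\int\omega})$.
\item[(A2)] Let $p,p'$ be the midpoints of the top sides of the
rectangles to the right and left of a ray $r$. Join them by the
vertical segments to the zero and the arc of $\partial\widehat\Sigma$
through the foot of $r$. Then $w_{p'}\circ w_p^{-1}$ is within
$\epsilon$ of $w\mapsto e^{-\int\omega}(w+\sigma_r(p))$.
\end{enumerate}
Along a vertical segment $|e^{\int\omega}|$ is bounded above and below.
The same therefore holds for $|\sigma_r(p)|$ in (A2).

\begin{thm}[abelianization]\label{thm:abel}
Suppose that $y$ is regular, $\epsilon$ is sufficiently small, and
$\rho$ is $\epsilon$-close to $s$. Then there is a datum
$A_y(\rho)\in\St$ within distance $C\epsilon$ of $s$ such that
$N_y(A_y(\rho))=\rho$. It does not depend on the framing, and $A_y$ is
holomorphic near $\rho$.
\end{thm}

\begin{proof}
For $p$ inside one of the rectangles or on its bottom side, let $p^*$
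be the point of the top side above it, and put
$w_p=\exp(\int_p^{p^*}\omega)\,w_{p^*}$. Then (A1) holds, with
$C\epsilon$ in place of $\epsilon$, for all horizontal segments of
length at most $\delta$, and for all such vertical segments that cross
no slit. We only use vertical segments of this kind.

\step{Step 1: endpoints.} Let $p_0,p_1,\dots$ be points spaced $\delta$
apart along a leaf $l$ of $\widetilde\Sigma$. Each
$w_{p_j}\circ w_{p_{j+1}}^{-1}$ is within $C\epsilon$ of $\diag(1,0)$.
In the coordinates $1/w$, it maps the unit disk into the disk of radius
$C\epsilon$, with derivative at most $C\epsilon$. The disks
$\{|w_{p_j}|\ge1\}$ therefore shrink to a point $b^+(l)$. Put
$b^-(l)=b^+(\iota l)$. For $p\in l$, both $1/w_p(b^+(l))$ and
$w_p(b^-(l))$ are $O(\epsilon)$.

Suppose that $l$ and $l'$ meet a vertical segment through $p$, and that
from there they bound a strip of length $\ell$ in the forward direction
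with no zero between them. The vertical segments across this strip
cross no slit, except possibly within $\delta$ of its ends. By (A1),
$b^+(l')$ lies in the disk $\{|w_{p_j}|\ge1\}$ for
$j\delta\le\ell-\delta$. For small $\epsilon$ it follows that
\begin{equation}\label{eq:holder}
\bigl|1/w_p(b^+(l))-1/w_p(b^+(l'))\bigr|\le C\epsilon e^{-\ell}.
\end{equation}
The corresponding estimate holds for $b^-$. In particular the two sides
of a ray have the same point $b^+$.

\step{Step 2: crossing the leaves.} Let $J$ be a vertical segment from
$p$ to $p'$. At each crossing with a critical leaf, the leaves on the
two sides share one endpoint. Take the parabolic transformation (or the
identity) that fixes this endpoint and sends the other endpoint of the
first leaf to that of the second. If the crossing is at distance $\ell$
from the zero, \eqref{eq:holder} shows that this transformation is
within $C\epsilon e^{-\ell}$ of the identity in the coordinate $w_p$.
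By \eqref{eq:count}, the ordered product $m_J$ of these transformations
converges, and is within $C\epsilon$ of the identity.

We claim that $m_J$ takes the endpoints of the leaf through $p$ to
those of the leaf through $p'$. Cut $J$ at the crossings whose distance
from the zeros is at most $\ell$. This leaves $O(\ell)$ intervals. For
each interval, the endpoints of the two extreme leaves differ by
$O(e^{-\ell})$. The factors of $m_J$ inside the intervals differ from
the identity by $O(\ell e^{-\ell})$ in total. So the claim holds up to
an error $O(\ell e^{-\ell})$, and we let $\ell\to\infty$.

\step{Step 3: the datum.} Call a M\"obius coordinate $W$ \emph{adapted}
to $l$ if $W(b^-(l))=0$ and $W(b^+(l))=\infty$. Such a coordinate is
unique up to a factor in $\C^*$. Declare $W$ to be parallel along $l$,
and parallel to $W\circ m_J^{-1}$ across $J$. The two vertical sides of
a rectangle give the same product $m_J$. We therefore obtain a flat
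$\C^*$-bundle, which extends across the slits by the same rule, and on
which $\iota$ acts by $W\mapsto1/W$. Parallel coordinates on the two
sides of a ray differ by a translation, and this defines the multiplier
of the ray. The bundle and the multipliers make up $A_y(\rho)$.

Cutting $J$ as in Step 2 shows that $W\circ m_J^{-1}\circ W^{-1}$ is
the ordered product of the corresponding translations of $W$ and $1/W$.
This is the transport of \S\ref{sec:stokes}, written in a parallel
trivialization. Hence $N_y(A_y(\rho))=\rho$, and the monodromy about
each zero is trivial.

\step{Step 4: comparison with $s$.} The coordinate
\[
\widetilde w_p=\frac{w_p-w_p(b^-)}{1-w_p/w_p(b^+)}
\]
is adapted to the leaf through $p$. It satisfies
$\widetilde w_{\iota p}=1/\widetilde w_p$ and is within $C\epsilon$ of
$w_p$. Along a vertical segment, (A1) and Step 2 show that
$\widetilde w_p$ is parallel to
$e^{\int\omega}(1+O(\epsilon))\widetilde w_{p'}$.

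The same conclusion for a horizontal segment requires the small
eigenvalue in (A1) to be known with small relative error. \emph{We
therefore include in} (A1) \emph{the requirement that the matrix have
determinant $e^{-\int\omega}$.} This requirement is preserved under
composition and by the extension made at the start of the proof. Since
$\widetilde w_p$ and $\widetilde w_{p'}$ are adapted to the same leaf,
the matrix relating them is diagonal. Its first entry is
$1+O(\epsilon)$ and its determinant is
$e^{-\int\omega}(1+O(\epsilon))$, which gives the conclusion. Thus the
flat bundle is within $C\epsilon$ of the one defined by $\omega$.

Now let $r,p,p'$ be as in (A2), and let $l,l'$ be the right and left
sides of $r$. Carry $\widetilde w_p$ vertically to $l$. By Step 2 the
resulting coordinate $W$ is within $C\epsilon$ of $w_p$. The new
multiplier, measured at $p$, is $-W(b^-(l'))$. We have
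$w_{p'}(b^-(l'))=O(\epsilon)$, so (A2) shows that this multiplier is
$\sigma_r(p)+O(\epsilon)$. In particular it is nonzero, and $A_y(\rho)$
is within $C\epsilon$ of $s$.

\step{Step 5: dependence on $\rho$.} The framing is locally bounded and
the disks of Step 1 shrink to a point. So $b^+(l)$ is the limit along
$l$ of any continuous $\rho$-equivariant map to hyperbolic space. It
depends only on $\rho$, and hence so does $A_y(\rho)$. If $\rho$ is
deformed slightly, the framing can be deformed holomorphically with it,
and (A1) and (A2) persist with $2\epsilon$. All the limits above are
then uniform, so $A_y$ is holomorphic.
\end{proof}

From now on (A1) always includes the condition on the determinant.

\begin{lem}\label{lem:continuity}
Suppose that one framing of $\rho$ satisfies the hypotheses of Theorem
\ref{thm:abel} for $(x,y')$, for all regular $y'$ near a regular $y$.
Then $A_{y'}(\rho)\to A_y(\rho)$ as $y'\to y$.
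\end{lem}

\begin{proof}
Leaf segments of any fixed length converge. So do the crossings of a
fixed vertical segment with the first $\ell$ units of the critical
leaves, and their order is eventually constant. By Step 1 the
corresponding endpoints converge, and hence so do the parabolic
transformations. The bound $C\epsilon e^{-\ell}$ in Step 2 is uniform,
so the infinite products converge as well.
\end{proof}

Suppose now that the zeros are simple and $y$ is regular. The
associated geodesic lamination $\lambda$ is maximal, with one ideal
triangle for each zero. We have
$H=H^1(\overline\Sigma;\C)^-=H^1(\Sigma;\C)^-$, and this is the space
of complex transverse cocycles for $\lambda$. The value of $a$ on an
arc between two triangles is the integral of $a$ along the
corresponding path between zeros, lifted so that $y$ is positive on it.
The Thurston pairing of $a$ with a transverse measure is a positive
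multiple of the integral of $a$ along the leaves.

We use the following sign convention. Let two adjacent triangles have
third vertices $w_-$ on the right and $w_+$ on the left, in a
coordinate adapted to their common side. Their shear-bend is
$\log(-w_+/w_-)$. Grafting increases its imaginary part.

\begin{thm}[Bonahon \cite{Bo}]\label{thm:bonahon}
Let $\lambda$ be a maximal geodesic lamination. A real transverse
cocycle is the shearing cocycle of a hyperbolic metric if and only if
it pairs positively with every nonzero transverse measure. The
shear-bend cocycle maps the open set of holonomies of pleated planes
with pleating locus $\lambda$ biholomorphically onto the set of
$\C/2\pi i\Z$-valued cocycles whose real part is such a shearing
cocycle.
\end{thm}

\begin{lem}\label{lem:pleated}
If the zeros are simple, every point of $\St$ near $s_0$ is $e^as_0$
for a small $a\in H$. If $\Re a$ is sufficiently large along the leaves
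of a regular $y$, then $N_y(e^as_0)$ is the holonomy of the pleated
plane with pleating locus $\lambda$ and shear-bend cocycle $a$.
\end{lem}

\begin{proof}
The boundary circle over a simple zero is invariant under $\iota$, so
$\omega$ has no period around it. We may therefore assume that $\omega$
vanishes there. The product of the three matrices
$\left(\begin{smallmatrix}0&1\\1&\sigma_j\end{smallmatrix}\right)$ is
scalar exactly when $\sigma_1=\sigma_2=\sigma_3=\pm i$. This proves the
first assertion. It also shows that a point of $\St$ is a flat bundle
with a trivialization at each zero, fixed by requiring $\sigma_r=-i$.
In that trivialization, the third vertex of a triangle is at $-i$ when
seen from the side on its left, and at $i$ when seen from the side on
its right.

Let $a$ be real and positive along the leaves. By Theorem
\ref{thm:bonahon} it is the shearing cocycle of a Fuchsian
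representation $\rho$. The endpoints of the geodesics satisfy
\eqref{eq:holder} with some exponential rate, so Steps 2 and 3 above
apply to them. The maps $m_J$ carry leaves to leaves along the
horocyclic foliation. The shear between two triangles is therefore
$\log(-w_+/w_-)$, where the third vertices are measured in parallel
coordinates. By the previous paragraph, the datum of $\rho$ is
$e^as_0$, and so $\rho=N_y(e^as_0)$. Both representations in the
statement are holomorphic in $a$ on a convex tube, and they agree for
real $a$.
\end{proof}

\section{Osculating coordinates}\label{sec:osc}

We obtain framings of $\rho_t$ from osculating M\"obius transformations
(compare \cite{T1}). Let $R$ be a nowhere vanishing holomorphic
function on an $\iota$-invariant open subset of $\Sigma$, with
$R\circ\iota=R$. Define $w_p$ by requiring that $w_p\circ f_t$ and
$\exp\int_pR\,dz$ have the same $2$-jet at $p$. Let $E$ be the
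Schwarzian of $f_t$ minus that of $\exp\int R\,dz$. Then
\[
w_p\circ f_t=\exp\int_pR\,dz+\tfrac16R(p)E(p)\,(z-z(p))^3+\cdots .
\]
Differentiating with respect to $p$ gives
\begin{equation}\label{eq:riccati}
\frac{dw_p}{dz(p)}=-R\,w_p-\frac{E}{2R}\,(w_p-1)^2 .
\end{equation}
The last term corresponds to a traceless matrix. Consider a path on
which $\Re(R\,dz)\ge0$, apart from an error of bounded total mass.
Gronwall's inequality shows that $w_p\circ w_{p'}^{-1}$ is represented
by a matrix of determinant $e^{-\int R\,dz}$ of the form
\begin{equation}\label{eq:LG}
\diag\bigl(1,e^{-\int R\,dz}\bigr)+O\Bigl(\int|E/R|\,|dz|\Bigr),
\end{equation}
provided the last integral is bounded.

\begin{lem}\label{lem:oper}
Let $t=|t|e^{-i\vartheta}$, and let $(x_\vartheta,y)$ be a transverse
pair. Then $\rho_t$ is $\epsilon$-close to $e^{t\zeta}s_0$, where
$\epsilon\to0$ as $|t|\to\infty$.
\end{lem}

\begin{proof}
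The datum $e^{t\zeta}s_0$ has scale $(|t|,x_\vartheta)$. Take $R=t$, so
that $E=v$. Since $v$ is bounded on $\Sigma_\delta$, condition (A1)
follows from \eqref{eq:LG}.

At a zero of order $k$, put $\nu=1/(k+2)$ and measure $z$ from the
zero. Then $z^{2\nu}$ is a local coordinate on $X$, so
\[
v=\frac{1-4\nu^2}{2z^2}+O(|z|^{4\nu-2}).
\]
Use the variable $\eta=tz$. Deform the path of (A2) so that it follows
the imaginary $\eta$-axis, with a detour along the right half of the
unit circle. The functions $e^{\pm\eta}$ are bounded on this path. In
the variable $\eta$, the last coefficient of \eqref{eq:riccati} is
$v/(2t^2)$, and it converges in $L^1$ on the path to
$(1-4\nu^2)/(4\eta^2)$. So the transition between the coordinates
$e^{\eta}w_p$ at the two ends converges to the transition from
$-i\infty$ to $i\infty$ for the model Schwarzian
$(1-4\nu^2)/(2\eta^2)-\frac12$.

The developing maps of the model are ratios of solutions of
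$\psi''=(\frac14+(\nu^2-\frac14)\eta^{-2})\psi$. One solution is
$\psi(\eta)=\sqrt{\eta/\pi}\,K_\nu(\eta/2)$, where $K_\nu$ is the
modified Bessel function. It is asymptotic to $e^{-\eta/2}$ for
$|\arg\eta|<3\pi/2$. The limiting coordinates at $\pm i\infty$ are thus
given by the ratios $\psi(e^{\mp i\pi}\eta)/\psi(\eta)$. The connection
formula for $K_\nu$ reads
\[
\psi(e^{-i\pi}\eta)-\psi(e^{i\pi}\eta)=-2i\cos(\pi\nu)\,\psi(\eta).
\]
This gives (A2) with the multiplier \eqref{eq:base}.
\end{proof}

Write $A_\theta$ and $N_\theta$ for the maps associated to $y_\theta$.
For regular $\theta$, define
\[
F_\theta(t)=e^{-t\zeta}A_\theta(\rho_t),\qquad
|\arg t+\theta|\le\pi/3,\quad |t|\text{ large}.
\]
By Theorem \ref{thm:abel} and Lemma \ref{lem:oper}, $F_\theta$ is a
holomorphic map to $\St$. It tends to $s_0$ as $|t|\to\infty$,
uniformly in $\theta$. Let $G_\theta(t)\in H^1(\Sigma;\C)$ be the small
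cohomology class of the form $\omega$ in the datum $F_\theta(t)$.

\begin{lem}\label{lem:asymptotic}
Along the ray $\arg t=-\theta$, the function $G_\theta$ has the
asymptotic expansion $\sum_{n\ge1}\Pi_nt^{1-2n}$.
\end{lem}

\begin{proof}
It suffices to evaluate on a curve $\beta$ from Lemma \ref{lem:loops}.
Let $R$ be the truncation of $P$ after the term $P_nt^{1-2n}$. Then
$E=O(t^{-2n})$ on $\beta$, by \eqref{eq:formal}. As in
\eqref{eq:length}, it follows from \eqref{eq:LG} that
$\mathscr L_\beta(\rho_t)=\int_\beta R\,dz+O(t^{-2n-1})$. On the other
hand $\rho_t=N_\theta(e^{t\zeta}F_\theta(t))$, so \eqref{eq:length}
gives
$\mathscr L_\beta(\rho_t)=t\zeta(\beta)+G_\theta(t)(\beta)+O(e^{-c|t|})$.
Both equations hold modulo $2\pi i$. Both right sides are
$t\zeta(\beta)+o(1)$, so they are equal.
\end{proof}

\section{Changing the direction}\label{sec:fourier}

Let $\theta,\theta'$ be regular, with $|\theta-\theta'|\le\pi/4$. Let
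$\Delta\subset\C$ be the closed sector between these two directions,
and put $K=A_{\theta'}\circ N_\theta$.

\begin{lem}\label{lem:transition}
Let $\vartheta$ differ from both $\theta$ and $\theta'$ by less than
$\pi/2$. If $s$ has scale $(\tau,x)$, with $x$ near $x_\vartheta$ and
$\tau$ large, then $K(s)$ is defined and lies within $Ce^{-c\tau}$ of
$s$. If $\theta'=\theta$ then $K(s)=s$.
\end{lem}

\begin{proof}
We check that the framing of $N_\theta(s)$ makes it
$Ce^{-c\tau}$-close to $s$ for the pair $(x,y_{\theta'})$. Condition
(A1) is Lemma \ref{lem:diag}. The path in (A2) crosses exactly one foot
of a critical leaf of $y_\theta$, namely that of the ray with the same
label $r$. Its other crossings occur at a definite distance along the
critical leaves, so together they contribute $O(e^{-c\tau})$. The
factors (a) are bounded on this path, because $x$ vanishes on it. This
proves (A2), and Theorem \ref{thm:abel} applies.

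If $\theta'=\theta$, the coordinates $w_p$ are already adapted, and the
factors (b) and (c) express the parabolic transformations of Step 2. So
the construction returns $s$.
\end{proof}

The point of this lemma is that $\vartheta$ ranges over almost a
half-circle, and that the imaginary part of $a$ is arbitrary. This has
strong consequences for the Fourier series of $K$. Let $\mathscr O$ be
the ring of germs of holomorphic functions on $\St$ at $s_0$.

\begin{thm}[support]\label{thm:support}
There is a constant $c_0>0$, independent of $\theta$ and $\theta'$,
with the following property. Put
\[
\Gamma_0=\{\gamma\in\Gamma-\{0\}:\ |\zeta(\gamma)|\ge c_0\|\gamma\|\}.
\]
For each $u\in\mathscr O$ there are constants $C,T_0$, and holomorphic
functions $u_\gamma$ on a common neighborhood $U'$ of $s_0$, such that
$|u_\gamma|\le Ce^{T_0|\zeta(\gamma)|}$ and
\begin{equation}\label{eq:fourier}
u\bigl(e^{-a}K(e^as')\bigr)=u(s')+
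\sum_{\gamma\in\Gamma_0,\ \zeta(\gamma)\in\Delta}u_\gamma(s')\,e^{-a(\gamma)}
\end{equation}
for $s'\in U'$ and $\Re a=\tau x$ as in Lemma \ref{lem:transition}.
\end{thm}

\begin{proof}
Choose $U'$ relatively compact in a neighborhood on which $u$ is
bounded. For large $\tau$, the left side of \eqref{eq:fourier} is
bounded and holomorphic, and it is periodic under $2\pi iH_\Z$. When
$\vartheta$ ranges over a compact interval, the allowed values of
$\Re a$ contain a connected open set on which these properties hold. So
there is a single Fourier expansion
$\sum_{\gamma\in\Gamma}u_\gamma(s')e^{-a(\gamma)}$. Integration over
$\Im a$ shows that $u_\gamma$ is holomorphic and that
\begin{equation}\label{eq:cauchy}
|u_\gamma|\le Ce^{\tau x(\gamma)}
\end{equation}
for every allowed $(\tau,x)$.

Let $\tau\to\infty$. The left side of \eqref{eq:fourier} tends to
$u(s')$, so $u_0=u$. If $u_\gamma\ne0$, then \eqref{eq:cauchy} shows
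that $x(\gamma)\ge0$ for every allowed $x$. In particular
$\Re(e^{-i\vartheta}\zeta(\gamma))\ge0$ for all $\vartheta$ within
$\pi/2$ of both $\theta$ and $\theta'$. This means that
$\zeta(\gamma)\in\Delta$.

The allowed $x$ also include a ball of some radius $c_0$ about
$x_\theta$. This radius is uniform, by compactness and periodicity in
the angles. Hence $|\zeta(\gamma)|\ge x_\theta(\gamma)\ge c_0\|\gamma\|$.
Finally, \eqref{eq:cauchy} with $x=x_\theta$ and a fixed $\tau=T_0$
gives the stated bound.
\end{proof}

The number of $\gamma\in\Gamma_0$ with $|\zeta(\gamma)|\le L$ grows at
most polynomially in $L$. In particular $\zeta(\Gamma_0)$ is discrete,
although $\zeta(\Gamma)$ is usually dense in $\C$.

\begin{lem}\label{lem:regular}
Fix a regular $\theta$ and $L>0$. If $\theta'$ is sufficiently close to
$\theta$, then \eqref{eq:fourier} has no terms with
$0<|\zeta(\gamma)|\le L$.
\end{lem}

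\begin{proof}
Take $\theta',\theta''$ on the same side of $\theta$. If they are close
enough to $\theta$, the closed sector between them contains no point of
$\zeta(\Gamma_0)$ of modulus at most $2L$. By Theorem
\ref{thm:support}, the map $A_{\theta''}N_{\theta'}$ then moves data of
scale $(\tau,x_\theta)$ by $O(e^{-\sqrt2L\tau})$. We have
\[
A_{\theta''}N_\theta=(A_{\theta''}N_{\theta'})(A_{\theta'}N_\theta),
\]
so the functions \eqref{eq:fourier} for $\theta'$ and $\theta''$ differ
by $O(e^{-\sqrt2L\tau})$. As in \eqref{eq:cauchy}, their coefficients
with $|\zeta(\gamma)|\le L$ agree. By Lemma \ref{lem:continuity} and
dominated convergence, the coefficients with $\gamma\ne0$ tend to zero
as $\theta'\to\theta$. Hence they vanish.
\end{proof}

Since $A_{\theta'}(\rho_t)=K(A_\theta(\rho_t))$, we may put $a=t\zeta$
and $s'=F_\theta(t)$ in \eqref{eq:fourier}. Where both sides are
defined, we obtain
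\begin{equation}\label{eq:jump}
u(F_{\theta'}(t))=u(F_\theta(t))+
\sum_\gamma u_\gamma(F_\theta(t))\,e^{-t\zeta(\gamma)} .
\end{equation}

\begin{lem}\label{lem:halfplane}
For large $T$, each $F_\theta$ extends to a holomorphic map from the
half-plane $\Re(te^{i\theta})\ge T$ to $\St$. The image shrinks to
$s_0$ as $T\to\infty$, uniformly for regular $\theta$ in a bounded
interval.
\end{lem}

\begin{proof}
We extend $F_{\theta'}$ to the part of its half-plane where
$\theta'\le-\arg t\le\theta'+\pi/2$. The other part is symmetric.
Choose a regular $\theta$ between $\theta'+\pi/6$ and $\theta'+\pi/4$.
Then $F_\theta(t)$ is defined on this region, and both
$\Re(te^{i\theta})$ and $\Re(te^{i\theta'})$ are at least $T/2$. So
$\Re(t\zeta(\gamma))\ge\frac12T|\zeta(\gamma)|$ when
$\zeta(\gamma)\in\Delta$. For large $T$ the sum in \eqref{eq:jump}
therefore converges uniformly, and it tends to zero as $T\to\infty$.
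Letting $u$ run through local coordinates on the group of Stokes data
gives the extension. It takes values in $\St$ by analytic continuation.
\end{proof}

\section{Continuation in the Borel plane}\label{sec:borel}

For $u\in\mathscr O$ and regular $\theta$, the function
$u\circ F_\theta$ is bounded on a half-plane $\Re(te^{i\theta})\ge T$.
Choose $t_0$ in that half-plane and put
\[
M_\theta u(\xi)=\frac1{2\pi i}\int_{t_0}^\infty u(F_\theta(t))\,e^{t\xi}\,\frac{dt}{t^2}.
\]
The integral is taken along a half-line in the half-plane on which
$e^{t\xi}$ decays. This defines a holomorphic function on the plane cut
along $e^{i\theta}[0,\infty)$, which is a \emph{major} in the sense of
\cite{E}. Changing $t_0$ adds an entire function.

The difference $B_\theta u$ of the boundary values on the left and
right of the cut is the inverse Laplace transform of
$t^{-2}\,u\circ F_\theta$. Thus
\begin{equation}\label{eq:laplace}
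|B_\theta u(\xi)|\le Ce^{T|\xi|},\qquad
u(F_\theta(t))=t^2\int_0^{e^{i\theta}\infty}B_\theta u(\xi)\,e^{-t\xi}\,d\xi .
\end{equation}

\begin{lem}[moving the cut]\label{lem:cut}
Let $\theta,\theta',\Delta$ be as in \S\ref{sec:fourier}, and let
$L>0$. On $\{|\xi|<L\}-\Delta$ we have
\[
M_{\theta'}u(\xi)=M_\theta u(\xi)+
\sum_{|\zeta(\gamma)|\le2L}M_\theta u_\gamma(\xi-\zeta(\gamma)),
\]
modulo a function that is holomorphic in the whole disk $\{|\xi|<L\}$.
The sum runs over the indices of \eqref{eq:fourier}.
\end{lem}

\begin{proof}
Multiply \eqref{eq:jump} by $t^{-2}e^{t\xi}$ and integrate along
$\arg t=-\theta$, starting from a point $t_0$ of large modulus. All
terms converge when $\Re(e^{-i\theta}\xi)<0$. If $|\zeta(\gamma)|>2L$
and $|\xi|<L$, then
\[
\Re\bigl(t(\xi-\zeta(\gamma))\bigr)\le
-\bigl(\tfrac1{\sqrt2}-\tfrac12\bigr)|t|\,|\zeta(\gamma)| .
\]
For $|t_0|$ large compared with $T_0$, these terms therefore sum to a
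holomorphic function on the disk. The remaining terms are finite in
number, and their cuts lie in $\Delta$. The complement of $\Delta$ in
the disk is connected, so the identity holds throughout it.
\end{proof}

Let $m>0$ be the least modulus of a point of $\zeta(\Gamma_0)$. Define
the finite set
\[
\Omega_L=\Bigl\{\zeta(\gamma_1)+\dots+\zeta(\gamma_n):\ n\ge0,\
\gamma_j\in\Gamma_0,\ \sum|\zeta(\gamma_j)|\le2L\Bigr\}.
\]

\begin{thm}\label{thm:endless}
Let $u\in\mathscr O$ and let $\theta$ be regular. Let $\beta$ be a path
in $\C-\Omega_L$ with $|\beta(0)|+\operatorname{length}(\beta)<L$,
starting off the cut or on a specified side of it. Then $M_\theta u$
continues analytically along $\beta$.
\end{thm}

\begin{proof}
There is nothing to prove for $L\le0$. Assume the statement for all $u$
and $\theta$, with $L$ replaced by any $L'\le L-m/2$.

Follow $\beta$ until it meets the cut. Choose a regular $\theta_1$ on
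the far side of the cut, with $\pi/8\le|\theta_1-\theta|\le\pi/4$. By
Lemma \ref{lem:cut}, the branch that we are continuing equals
\[
M_{\theta_1}u(\xi)+\sum_{|\zeta(\gamma)|\le2L}M_{\theta_1}u_\gamma(\xi-\zeta(\gamma))
\]
plus a function holomorphic in $\{|\xi|<L\}$. That disk contains
$\beta$. The new cuts meet the old one only at points of $\Omega_L$, so
every term is holomorphic at the point we have reached. We continue the
terms separately.

The term indexed by $\gamma$ is holomorphic until $\beta$ meets its
cut, say at $\xi=\zeta(\gamma)+re^{i\theta_1}$. The argument of
$\zeta(\gamma)$ is within $\pi/4$ of $\theta_1$, so
\[
|\xi|\ge\Re(e^{-i\theta_1}\xi)\ge r+\tfrac12|\zeta(\gamma)| .
\]
Put $L'=L-\frac12|\zeta(\gamma)|$. Then $r$ plus the remaining length
of $\beta$ is less than $L'$. Also
$\Omega_{L'}+\zeta(\gamma)\subset\Omega_L$. The inductive hypothesis
applies to the rest of $\beta$, translated by $-\zeta(\gamma)$, and
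continues this term to the end of the path.

For the term $M_{\theta_1}u$ we repeat the procedure. Between two
repetitions the argument of $\beta$ changes by at least $\pi/8$. Since
$\beta$ has finite length and avoids $0$, there are only finitely many
repetitions.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:resurgence}]
Let $u$ be the vector-valued germ that sends a datum $(\omega,\sigma)$
near $s_0$ to the small class $[\omega]$. Then
$u\circ F_\theta=G_\theta$. Replacing $\theta$ by $\theta+2\pi$
relabels the rays but does not change the flat bundle of
$A_\theta(\rho_t)$. So $G_\theta$ is periodic in $\theta$, and the
constants in \eqref{eq:laplace} are independent of $\theta$.

Apply Lemma \ref{lem:cut} with $L<m/2$, so that the sum is empty. Up to
functions holomorphic in the disk, the $M_\theta u$ are then branches
of a single function on the universal cover of $\{0<|\xi|<L\}$. The
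functions $B_\theta u$ are differences of consecutive branches. So they
too are restrictions of one holomorphic function $\widetilde B$ on this
cover. It is single-valued by periodicity. It is bounded because
\eqref{eq:laplace} holds on a dense set of rays. Hence it is
holomorphic at the origin.

By \eqref{eq:laplace} and Watson's lemma, $G_\theta$ has the asymptotic
expansion $\sum_j\widetilde B^{(j)}(0)\,t^{1-j}$. Comparison with Lemma
\ref{lem:asymptotic} shows that $B$ is the Taylor series of
$\widetilde B$. Thus $B$ converges near the origin. Since it is the
difference of two branches of $M_\theta u$, part (i) follows from
Theorem \ref{thm:endless}.

Let $\theta$ be regular and let $L$ be arbitrary. By Lemma
\ref{lem:regular}, the sum in Lemma \ref{lem:cut} vanishes for
$\theta'$ close to $\theta$. Taking $\theta'$ on either side of
$\theta$, we see that both branches of $M_\theta u$ continue across the
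segment $e^{i\theta}(0,L)$. So $B_\theta u$ is the analytic
continuation of $B$ along the whole ray, and \eqref{eq:laplace} gives
part (ii). It also gives
\begin{equation}\label{eq:identity}
\Pi_\theta(t)=t\zeta+G_\theta(t).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shearbend}]
By Lemma \ref{lem:pleated} and \eqref{eq:identity}, we have
$e^{t\zeta}F_\theta(t)=e^{\Pi_\theta(t)}s_0$. Therefore
\[
\rho_t=N_\theta\bigl(e^{\Pi_\theta(t)}s_0\bigr)
\]
for large $t$ with $|\arg t+\theta|\le\pi/3$. On the half-plane
$\Re(te^{i\theta})>T$, the difference $\Pi_\theta(t)-t\zeta$ is bounded
uniformly in $\theta$, by Lemma \ref{lem:halfplane}. So
$\Re\Pi_\theta(t)\ge T-C$ on the unit tangent vectors of the leaves.
For large $T$ both sides of the displayed equation are thus holomorphic
on the half-plane, and their characters agree there. As $\rho_t$ is
irreducible, they are conjugate. Lemma \ref{lem:pleated} completes the
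proof.
\end{proof}

\section{Application: wall-crossing}\label{sec:wall}

Theorem \ref{thm:support} describes the jump of $\Pi_\theta$ across any
direction by a convergent series. In the simplest case we can sum this
series. For polynomial differentials the resulting formula is that of
\cite{DDP}.

\begin{thm}\label{thm:wall}
Let $q$ have simple zeros. Suppose that the direction $\theta_0$
contains exactly one saddle connection, and that its endpoints are
distinct. Let $\kappa$ be a lift oriented in the direction $\theta_0$,
and put $\hat\kappa=\kappa-\iota\kappa$. For large $t$ with
$\arg t=-\theta_0$, the limits
$\Pi^\pm=\lim_{\theta\to\theta_0^\pm}\Pi_\theta(t)$ exist, and
\[
\Pi^+(\beta)=\Pi^-(\beta)+2\,(\hat\kappa\cdot\beta)\,
\log\bigl(1+e^{-\Pi^-(\kappa)}\bigr)
\]
for all $\beta\in H_1(\Sigma;\Z)$. The function $B$ cannot be continued
along the closed segment from $0$ to $\zeta(\kappa)$. In particular the
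Voros series diverges.
\end{thm}

\begin{proof}
As in Lemma \ref{lem:continuity}, the endpoints and the products $m_J$
converge when $\theta\to\theta_0$ from either side. In the limit, the
triangles at the ends of $\kappa$ form a quadrilateral, and the two
limits differ by the choice of its diagonal.

Suppose that $J$ crosses a spike of the quadrilateral, away from
$\kappa$ and $\iota\kappa$. The one or two parabolic factors that arise
fix the same vertex, so their product is the same in both limits.

Now let $J$ cross $\kappa$ from right to left. Let $w$ be adapted to
the leaf on the right, and let the leaf on the left have endpoints
$w(b^-)=b$ and $1/w(b^+)=b'$. For $\theta<\theta_0$ we move $b^-$ first
and then $b^+$. For $\theta>\theta_0$ the order is reversed. The two
parallel continuations of $w$ are, respectively,
\[
(1-bb')\,\frac{w-b}{1-b'w}\qquad\text{and}\qquad
\frac1{1-bb'}\,\frac{w-b}{1-b'w}.
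\]
In the first case the coordinate $w-b$ is adapted to the diagonal, and
the other two vertices are at $-b$ and $(1-bb')/b'$. Hence
$e^{\Pi^-(\kappa)}=(1-bb')/bb'$. The ratio of the second continuation
to the first is therefore $(1+e^{-\Pi^-(\kappa)})^2$. Adding the
contributions of the crossings of $\beta$ with $\kappa$ and
$\iota\kappa$ gives the formula. There is no ambiguity in the
logarithm, since $\Pi^\pm=t\zeta+o(1)$.

The class $\hat\kappa$ is nonzero because $\zeta(\hat\kappa)\ne0$. So
$|\Pi^+-\Pi^-|$ is comparable to $e^{-|t|\,|\zeta(\kappa)|}$. If $B$
continued along the closed segment, it would be holomorphic in a thin
sector of radius greater than $|\zeta(\kappa)|$. Cauchy's theorem and
the uniform bound in Theorem \ref{thm:resurgence}(ii) would then make
$\Pi^+-\Pi^-$ exponentially smaller than this.
\end{proof}

\section{Application: the grafting lamination}\label{sec:thurston}

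Let $q$ have simple zeros, and let $\lambda(t)$ be the grafting
lamination of $Z_t$ (see \cite{KT}). By \eqref{eq:dumas}, the
differential $q_t=t^{-2}\phi_F(\lambda(t))$ tends to $q$ as
$|t|\to\infty$. Its square root has a period class $\zeta_t\in H$ close
to $\zeta$. The class
\[
y(t)=\Im(t\zeta_t)\in H_\R
\]
is the period coordinate of $\lambda(t)$: the measured foliation of the
form $y(t)$ represents this lamination.

\begin{thm}\label{thm:thurston}
Let $\theta$ be regular, with $|\theta|\le\pi/4$. As $t\to+\infty$,
\[
y(t)=\Im\Pi_\theta(t)+O(e^{-ct}).
\]
Consequently there is an asymptotic expansion in $Q(X)$,
\[
2\phi_T(\lambda(t))+\phi_F(\lambda(t))\sim
2\phi_0+\psi_0+\psi_1t^{-2}+\psi_2t^{-4}+\cdots,
\]
in which $\psi_0$ is determined by
$\Im[\psi_0/(2\sqrt q)]=-\Im[v\,dz]$.
\end{thm}

\begin{proof}
At first let $t=|t|e^{-i\vartheta}$ be any large complex number. The
pair $(x_\vartheta,y(t)/|t|)$ is close to $(x_\vartheta,y_\vartheta)$,
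so it is transverse. Suppose that $y(t)$ is regular. By Theorem
\ref{thm:abel} and Lemmas \ref{lem:pleated} and \ref{lem:oper}, the
representation $\rho_t$ has a pleated plane along $\lambda(t)$ with
cocycle $a=t\zeta+o(1)$. The pleated plane of $Z_t$ given by Thurston's
construction has the same pleating locus and holonomy, and its bending
measure is $\lambda(t)$. By Theorem \ref{thm:bonahon},
\begin{equation}\label{eq:congruence}
y(t)-\Im a\in2\pi H_\Z .
\end{equation}
So $y(t)-\Im(t\zeta)$ is within $o(1)$ of the lattice $2\pi H_\Z$.

Maximal measured laminations are dense, and $\phi_T$ is a homeomorphism
\cite[\S4]{D1}. We can therefore make $y(t)$ regular by an arbitrarily
small change of $\phi_0$. Our estimates are uniform in $\phi_0$, so the
last conclusion holds for all large $t$. The function
$y(t)-\Im(t\zeta)$ is continuous on a connected neighborhood of
infinity, and it is odd because $Z_{-t}=Z_t$. The nearest lattice point
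is thus constant and odd, hence zero. So \eqref{eq:congruence} improves
to $y(t)=\Im a$.

Now take $t>0$, and let $\beta$ be a curve from Lemma \ref{lem:loops}.
Apply \eqref{eq:length} to the two foliations $y(t)$ and $y_\theta$.
Both $a(\beta)$ and $\Pi_\theta(t)(\beta)$ are within $O(e^{-ct})$ of
the branch of $\mathscr L_\beta(\rho_t)$ near $t\zeta(\beta)$. This
proves the first assertion when $y(t)$ is regular. The general case
follows by perturbing $\phi_0$ again.

The map $q'\mapsto\Im[\sqrt{q'}]$ is real-analytic near $q$. Its
derivative $\psi\mapsto\Im[\psi/(2\sqrt q)]$ is an isomorphism
$Q(X)\to H_\R$, because the forms $\psi/\sqrt q$ are exactly the odd
holomorphic differentials on $\overline\Sigma$. We have shown that
$\Im\zeta_t\sim\Im(\zeta+\sum\Pi_nt^{-2n})$. Applying the inverse map
gives $q_t\sim q+\psi_0t^{-2}+\psi_1t^{-4}+\cdots$, with $\psi_0$ as
stated. Finally, $2\phi_T(\lambda(t))=2\phi_0-t^2q$.
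\end{proof}

\section{Application: the formal developing map}\label{sec:local}

The same argument applies to the value of $P$ at a point
$p_0\in\Sigma$. Add $p_0$ and $\iota p_0$ to the vertices of the
triangulation and to the set $V$ in the definition of $H$. They carry
no rays, but saddle connections are now allowed to end at them.

\begin{thm}\label{thm:local}
With these conventions, the conclusions of Theorem
\ref{thm:resurgence} hold for
\[
B_{p_0}(\xi)=\sum_{n\ge1}P_n(p_0)\frac{\xi^{2n+1}}{(2n+1)!}.
\]
Let $\theta$ be regular, let $t$ be large with
$|\arg t+\theta|\le\pi/3$, and let $W$ be a coordinate adapted to the
leaf through a lift of $p_0$. Then
\[
\frac{d}{dz}\log(W\circ f_t)\Big|_{p_0}
=t+t^3\int_0^{e^{i\theta}\infty}B_{p_0}(\xi)\,e^{-t\xi}\,d\xi .
\]
\end{thm}

\begin{proof}
Work with homomorphisms in place of conjugacy classes, and add the
M\"obius transformation $w_{p_0}$ to the Stokes datum. A change of
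gauge multiplies it by $h(p_0)$, and $H$ leaves it fixed. For $s_0$ we
take it to be the identity. The map $N_y$ now gives a homomorphism, and
$A_y$ records the adapted coordinate $\widetilde w_{p_0}$. We measure
the distance between data near $e^aU$ after translating them by
$e^{-a}$.

By Step 4 in the proof of Theorem \ref{thm:abel}, $\widetilde w_{p_0}$
is within $C\epsilon$ of $w_{p_0}$. So that theorem and Lemmas
\ref{lem:continuity} and \ref{lem:transition} hold for the enlarged
data. Normalize $f_t$ to have the $2$-jet of $e^{t(z-z(p_0))}$ at
$p_0$. Then Lemma \ref{lem:oper} holds as well, and
\S\S\ref{sec:fourier}--\ref{sec:borel} apply without change.

Let $u$ be the logarithmic derivative at $1$ of the M\"obius
transformation in the datum, minus $1$. It is invariant under changes
of gauge, and
\[
t\,\bigl(1+u(F_\theta(t))\bigr)=\frac{d}{dz}\log(W\circ f_t)\Big|_{p_0}.
\]
Now use the framing of \S\ref{sec:osc} with $R$ a truncation of $P$. By
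\eqref{eq:LG}, condition (A1) holds with $\epsilon=O(t^{-2n-1})$. By
Step 1, the points $b^\pm$ are then within $O(t^{-2n-1})$ of $\infty$
and $0$ in the coordinate $w_{p_0}$. So the right side above equals
$R(p_0)(1+O(t^{-2n-1}))$. Thus $u\circ F_\theta$ has the asymptotic
expansion $\sum P_n(p_0)t^{-2n}$, and it is periodic in $\theta$. The
proof of Theorem \ref{thm:resurgence} in \S\ref{sec:proof} now applies
to $u$.
\end{proof}

\begin{thebibliography}{GMN2}

\bibitem[A]{A} D.~G.~L. Allegretti, \emph{Voros symbols as cluster
coordinates}, J. Topol. 12 (2019).

\bibitem[Ba]{Ba} S.~Baba, \emph{Bers' simultaneous uniformization and
the intersection of Poincar\'e holonomy varieties}, Geom. Funct. Anal.
33 (2023).

\bibitem[Bo]{Bo} F.~Bonahon, \emph{Shearing hyperbolic surfaces,
bending pleated surfaces and Thurston's symplectic form}, Ann. Fac.
Sci. Toulouse Math. (6) 5 (1996).

\bibitem[BD]{BD} F.~Bonahon and G.~Dreyer, \emph{Hitchin characters and
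geodesic laminations}, Acta Math. 218 (2017).

\bibitem[DDP]{DDP} E.~Delabaere, H.~Dillinger and F.~Pham,
\emph{R\'esurgence de Voros et p\'eriodes des courbes
hyperelliptiques}, Ann. Inst. Fourier 43 (1993).

\bibitem[D1]{D1} D.~Dumas, \emph{The Schwarzian derivative and measured
laminations on Riemann surfaces}, Duke Math. J. 140 (2007).

\bibitem[D2]{D2} D.~Dumas, \emph{Holonomy limits of complex projective
structures}, Adv. Math. 315 (2017); arXiv:1105.5102.

\bibitem[DN]{DN} D.~Dumas and A.~Neitzke, \emph{Opers and nonabelian
Hodge: numerical studies}, arXiv:2007.00503.

\bibitem[E]{E} J.~\'Ecalle, \emph{Les fonctions r\'esurgentes} I--III,
Publ. Math. Orsay, 1981--1985.

\bibitem[F]{F} A.~Fenyes, \emph{A dynamical perspective on shear-bend
coordinates}, arXiv:1510.05757.

\bibitem[GMN1]{GMN1} D.~Gaiotto, G.~Moore and A.~Neitzke,
\emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv.
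Math. 234 (2013).

\bibitem[GMN2]{GMN2} D.~Gaiotto, G.~Moore and A.~Neitzke,
\emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[HM]{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials
and foliations}, Acta Math. 142 (1979).

\bibitem[IN]{IN} K.~Iwaki and T.~Nakanishi, \emph{Exact WKB analysis
and cluster algebras}, J. Phys. A 47 (2014).

\bibitem[KT]{KT} Y.~Kamishima and S.~P. Tan, \emph{Deformation spaces
on geometric structures}, in Aspects of low-dimensional manifolds, Adv.
Stud. Pure Math. 20, 1992.

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Analyticity and
resurgence in wall-crossing formulas}, Lett. Math. Phys. 112 (2022).

\bibitem[N1]{N1} N.~Nikolaev, \emph{Existence and uniqueness of exact
WKB solutions for second-order singularly perturbed linear ODEs}, Comm.
Math. Phys. 400 (2023).

\bibitem[N2]{N2} N.~Nikolaev, \emph{Geometry and resurgence of WKB
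solutions of Schr\"odinger equations}, arXiv:2410.17224.

\bibitem[T1]{T1} W.~Thurston, \emph{Zippers and univalent functions},
in The Bieberbach conjecture, Math. Surveys Monogr. 21, 1986.

\bibitem[T2]{T2} W.~Thurston, \emph{Minimal stretch maps between
hyperbolic surfaces}, arXiv:math/9801039.

\bibitem[V]{V} A.~Voros, \emph{The return of the quartic oscillator:
the complex WKB method}, Ann. Inst. H. Poincar\'e Sect. A 39 (1983).

\end{thebibliography}

\end{document}
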